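\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}
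\allowdisplaybreaks

\begin{document}

\title{Sharp quantitative stability of Benjamin--Ono multisolitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded solution of the Benjamin--Ono equation that starts at $H^s(\R)$-distance $\delta$ from the multisolitons of order at most $N$ stays within distance $C\sqrt N\,\delta$ of them for all time. This holds for every $s>-\frac12$. The constant $C$ depends on neither $N$ nor the soliton parameters, and the factor $\sqrt N$ is optimal. When the number of solitons is unrestricted, we show that Lipschitz stability fails but that stability holds with modulus $\sqrt\delta$. This covers multisolitons of infinite order.

The main ingredient is a quantitative Beurling--Lax theorem for finite-dimensional subspaces of the Hardy space that are almost invariant under the backward shift.
\end{abstract}
\maketitle

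\section{Introduction}\label{S:1}

This paper concerns real-valued solutions of the Benjamin--Ono equation
\begin{equation}\label{BO}\tag{BO}
\partial_t u = H\partial_x^2 u-2u\partial_x u,
\end{equation}
a model for long internal waves in a deep fluid. Here $H$ is the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. Killip, Laurens, and Vi\c{s}an \cite{KLV} proved that \eqref{BO} is globally well-posed in $H^s(\R)$ for every $s>-\frac12$, and by a solution we always mean one of theirs.

The solitary waves of \eqref{BO} have the profiles
\[
R_z(x)=\frac{2\Im z}{|x-z|^2},\qquad z\in\C_+=\{\Im z>0\},
\]
and travel with speed $1/\Im z$. Multisoliton profiles are sums of these.

\begin{defi}[Multisolitons]
For $N\geq1$, let $\M_N$ be the set of sums $R_{z_1}+\dots+R_{z_n}$ with $0\leq n\leq N$ and $z_j\in\C_+$, repetitions allowed. Let $\M_\infty=\bigcup_N\M_N$.
\end{defi}

Sun \cite{Sun} showed that the sums with exactly $N$ terms are the classical $N$-soliton profiles
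\begin{equation}\label{Matsuno}
Q_{\Lambda,\vec c}=2\Re\tr M^{-1},\qquad M_{jk}(x)=\begin{cases}-i(x-c_j)-\frac1{2\la_j},&j=k,\\ -\frac1{\la_j-\la_k},&j\neq k,\end{cases}
\end{equation}
where $\vec c\in\R^N$ and $\Lambda=\{\la_1<\dots<\la_N<0\}$ is the set of negative eigenvalues of the Lax operator. The flow preserves each manifold $\M(\Lambda)=\{Q_{\Lambda,\vec c}:\vec c\in\R^N\}$. Our starting point is the following theorem of Badreddine, Killip, and Vi\c{s}an.

\begin{theorem}[\cite{BKV}]\label{T:BKV}
Given $-\frac12<s\leq\frac12$, a finite set $\Lambda\subset(-\infty,0)$, and $\eps>0$, there is $\delta>0$ such that
\[
\dist_{H^s}\bigl(u(0),\M(\Lambda)\bigr)<\delta\implies\sup_{t\in\R}\,\dist_{H^s}\bigl(u(t),\M(\Lambda)\bigr)<\eps .
\]
\end{theorem}

The proof in \cite{BKV} is by concentration compactness. It does not say how $\delta$ depends on $\eps$, on the spacing of $\Lambda$, or on the number of solitons. Our main theorem addresses all three, throughout the range of well-posedness.

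\begin{theorem}[Quantitative orbital stability]\label{T:main}
Fix $s>-\frac12$ and $A>0$. There is a constant $C=C(s,A)$ such that every solution of \eqref{BO} with $\|u(0)\|_{H^s}\leq A$ satisfies
\begin{align}
\sup_{t\in\R}\,\dist_{H^s}\bigl(u(t),\M_N\bigr)&\leq C\sqrt N\,\dist_{H^s}\bigl(u(0),\M_N\bigr)\qtq{for all}N\geq1,\label{main N}\\
\sup_{t\in\R}\,\dist_{H^s}\bigl(u(t),\M_\infty\bigr)&\leq C\,\dist_{H^s}\bigl(u(0),\M_\infty\bigr)^{1/2}.\label{main inf}
\end{align}
When $s=0$, \eqref{main N} holds with $C=13$ for all initial data.
\end{theorem}

The soliton speeds may be arbitrarily close to each other or to zero. The infinite-order multisolitons of Gassot and G\'erard \cite{GG} lie in the closure of $\M_\infty$, so \eqref{main inf} applies to their perturbations. Fixing $\Lambda$, we obtain Theorem~\ref{T:BKV} for every $s>-\frac12$, with $\delta$ proportional to $\eps$.

\begin{corollary}\label{C:Lambda}
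Fix $s>-\frac12$ and a finite set $\Lambda\subset(-\infty,0)$. There is $C=C(s,\Lambda)$ such that every solution with $\dist_{H^s}(u(0),\M(\Lambda))\leq1$ satisfies
\[
\sup_{t\in\R}\,\dist_{H^s}\bigl(u(t),\M(\Lambda)\bigr)\leq C\dist_{H^s}\bigl(u(0),\M(\Lambda)\bigr).
\]
\end{corollary}

The growth of the constant in \eqref{main N} cannot be reduced.

\begin{theorem}[Optimality]\label{T:sharp}
For every $s>-\frac12$, $A>0$, and $N\geq1$, there are a solution with $\|u(0)\|_{H^s}\leq A$ and a time $t$ such that
\[
\dist_{H^s}\bigl(u(t),\M_N\bigr)\geq\dist_{H^s}\bigl(u(t),\M_\infty\bigr)>\tfrac12\sqrt N\,\dist_{H^s}\bigl(u(0),\M_N\bigr).
\]
\end{theorem}

In particular, the exponent $\frac12$ in \eqref{main inf} cannot be replaced by $1$. We do not know whether some exponent in between is admissible.

\subsection{Prior work}
Orbital stability of one soliton in $H^{1/2}(\R)$ is due to Bennett et al.\ \cite{Bennett}. For $N$-solitons, the polynomial conservation laws lead to stability in $H^{N/2}(\R)$; see \cite{LW,Matsuno,NL}. Kenig and Martel \cite{KM} proved asymptotic stability in $H^{1/2}(\R)$ of well-separated solitons. Theorem~\ref{T:BKV} was the first result below the energy space, and its authors note that the restriction $s\leq\frac12$ is not essential to their method. For the cubic NLS and mKdV equations, Koch and Tataru \cite{KT} proved that the set of $N$-solitons is uniformly stable in $H^s(\R)$, $s>-\frac12$.

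Work on \eqref{BO} since \cite{BKV} has focused on the limits $t\to\pm\infty$. Gassot, G\'erard, and Miller \cite{GGM} proved soliton resolution for regular, decaying data. This was extended to infinite-order multisolitons in \cite{GG}, and to data in $H^s\cap L^1$ by Pan and Tian \cite{PT}. Asymptotic stability of multisolitons in $L^2(\R)$, on windows moving with the solitons, was proved in \cite{BKV2}. These asymptotic statements do not bound the distance to the multisolitons while the waves interact. We use \cite{BKV2} only in the proof of Theorem~\ref{T:sharp}.

\subsection{Structure of the argument}
Let $\Pi$ be the orthogonal projection of $L^2(\R)$ onto the Hardy space $L^2_+$ of functions with nonnegative frequencies. The Lax operator of \eqref{BO} acts on $L^2_+$ by
\[
L_uf=-i\partial_xf-\Pi(uf).
\]
We list its negative eigenvalues in increasing order as $\la_1(u),\la_2(u),\dots$, and continue the list with zeros if it is finite. For $u\in L^2(\R)$ and $1\leq N\leq\infty$, the quantity
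\[
\D_N(u)=\|u\|_{L^2}^2-4\pi\sum_{j\leq N}|\la_j(u)|
\]
is conserved. It is nonnegative by the Wu relation \cite{Wu,BKV}, and it vanishes only at multisolitons; see \cite{Sun,BKV} for finite $N$ and \cite{PT} for $N=\infty$. We prove a quantitative form of this characterization.

\begin{theorem}[Stability of the trace inequality]\label{T:trace}
For every real $u\in L^2(\R)$,
\begin{alignat}{2}
\D_N(u)&\leq\dist_{L^2}(u,\M_N)^2&&\leq169\,N\,\D_N(u)\qtq{for}1\leq N<\infty,\label{trace N}\\
\D_\infty(u)&\leq\dist_{L^2}(u,\M_\infty)^2&&\leq C\,\|u\|_{L^2}\sqrt{\D_\infty(u)},\label{trace inf}
\end{alignat}
where $C$ is an absolute constant.
\end{theorem}

The case $s=0$ of Theorem~\ref{T:main} follows immediately.

In Section~\ref{S:Multi} we express $\D_N$ through a sum of two squares, one of which measures how far a subspace of $L^2_+$ is from being invariant under the backward shift. This identity is a form of the boson--fermion correspondence \cite{ML}. In rank one it is the Hankel operator inequality used by Pocovnicu \cite{Poc}. Exact shift invariance and Beurling's theorem were used by Pan and Tian \cite{PT} to identify the zeros of $\D_\infty$.

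Section~\ref{S:Beurling} shows that an almost invariant subspace is close to an invariant one, which gives \eqref{trace N}. The invariant subspace comes from the theory of Adamjan, Arov, and Kre\u{\i}n \cite{AAK}, and we study it through Lyapunov equations, as in \cite{Glover}. That theory provides one of the two inclusions we need. The main work is to obtain the other without assuming any spectral gap.

Section~\ref{S:Inf} proves \eqref{trace inf}. The gauge factor $\exp(i\int u)$, familiar from \cite{Tao}, turns out to be almost analytic. We correct it to an analytic function by a $\bar\partial$ argument of the kind used for the corona theorem; see \cite[Ch.~VIII]{Garnett}. Section~\ref{S:OStab} passes from $L^2(\R)$ to $H^s(\R)$ with no further loss in $N$, and Section~\ref{S:Sharp} proves Theorem~\ref{T:sharp}.

\section{Notation and preliminaries}\label{S:Prelims}

The Fourier transform is $\widehat f(\xi)=(2\pi)^{-1/2}\int e^{-ix\xi}f(x)\,dx$. We write $\langle f,g\rangle=\int\bar fg$ and $\|f\|_{H^s}=\|(1+|\xi|)^s\widehat f\,\|_{L^2}$. An unlabeled norm is the $L^2$ norm or the operator norm. We set $u_+=\Pi u$, $\Pi_-=1-\Pi$, $L^2_-=\Ran\Pi_-$, and $H^s_+=\Pi H^s$. Potentials $u$ are always real, so $\|u\|_{H^s}^2=2\|u_+\|_{H^s}^2$. We abbreviate $\Res_u=(L_u+\kappa)^{-1}$.

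The following facts come from \cite{KLV} and \cite[Theorems~1.4 and~2.3, Lemma~2.2, Proposition~7.1]{BKV}.

\begin{prop}\label{P:known}
Fix $-\frac12<s\leq0$ and $A>0$. If $\|u\|_{H^s}\leq A$, then $L_u$ is self-adjoint, with form domain $H^{1/2}_+$ and essential spectrum $[0,\infty)$. For $\kappa\geq2$ sufficiently large, depending on $s$ and $A$,
\begin{gather}
\tfrac12(L_0+\kappa)\leq L_u+\kappa\leq\tfrac32(L_0+\kappa),\label{forms}\\
\|\Res_u\|_{H^s_+\to H^{s+1}_+}\lesssim1,\qquad\|vf\|_{H^s}\lesssim\|v\|_{H^s}\|f\|_{H^{s+1}}.\label{res0}
\end{gather}
The spectral measure $\mu_u$ of $u_+$ with respect to $L_u$ satisfies
\[
\beta(\kappa;u):=\langle u_+,\Res_uu_+\rangle=\int\frac{d\mu_u(E)}{E+\kappa}.
\]
Each negative eigenvalue $\la$ is simple, and $\mu_u(\{\la\})=2\pi|\la|$. Solutions of \eqref{BO} are bounded in $H^s$ in terms of $s$ and $\|u(0)\|_{H^s}$, and they conserve $\beta(\kappa;u)$ for all large $\kappa$.
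\end{prop}

Since $\beta$ determines $\mu_u$, the flow conserves $\mu_u$ and each $\la_j(u)$. Let $\nu_{N,u}$ be the measure obtained from $\mu_u$ by deleting its atoms at the negative eigenvalues $\la_j(u)$ with $j\leq N$. It is positive and conserved, and
\begin{equation}\label{D nu}
\D_N(u)=2\nu_{N,u}(\R)\qtq{for}u\in L^2(\R).
\end{equation}

\begin{lemma}\label{L:res}
Fix $s>-\frac12$ and $A>0$, and let $\kappa$ be sufficiently large. For $u,v$ in the ball of radius $A$ in $H^s$ and $\min(s,0)\leq r\leq s$,
\begin{gather}
\|\Res_u\|_{H^r_+\to H^{r+1}_+}\lesssim1,\qquad\|\Res_u-\Res_v\|_{H^r_+\to H^{r+1}_+}\lesssim\|u-v\|_{H^s},\label{res}\\
\|(L_u+\kappa)^sf\|\simeq\|f\|_{H^s}.\label{equiv}
\end{gather}
Moreover, $\sup_t\|u(t)\|_{H^s}\lesssim_{s,A}1$ for solutions with $\|u(0)\|_{H^s}\leq A$.
\end{lemma}

\begin{proof}
For $s\leq0$, use Proposition~\ref{P:known}, the resolvent identity, and operator monotonicity in \eqref{forms}.

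For $r\geq0$, Young's inequality in Fourier variables gives $\|uf\|_{H^r}\lesssim\|u\|_{H^r}\|f\|_{H^{r+3/4}}$. Thus $\Pi u\Res_0$ has norm $O(\kappa^{-1/4}\|u\|_{H^r})$ on $H^r_+$. For large $\kappa$ it follows that $L_u+\kappa:H^{r+1}_+\to H^r_+$ is an isomorphism, and \eqref{res} follows. The case $r=0$ and interpolation give \eqref{equiv} for $0\leq s\leq1$. The case $r=s-1$ then passes \eqref{equiv} from $s-1$ to $s$.

This proof of \eqref{equiv} uses only a bound on $u$ in $H^{\max(s-1,0)}$. As $\int(E+\kappa)^{2s}\,d\mu_u$ is conserved, the last claim follows by induction on $\lceil s\rceil$.
\end{proof}

\section{Multisolitons and the shift semigroup}\label{S:Multi}

A \emph{Blaschke product} will always mean a finite product $\theta(x)=\prod_j\frac{x-z_j}{x-\bar z_j}$ with $z_j\in\C_+$. We associate to it the multisoliton
\[
Q_\theta=\sum_jR_{z_j}=-i\theta'/\theta .
\]
Thus $\M_N=\{Q_\theta:\deg\theta\leq N\}$.

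\begin{lemma}\label{L:smooth}
For $Q\in\M_\infty$ and $k\geq0$, we have $\|Q\|_{L^\infty}\lesssim\|Q\|^2$ and $\|\partial_x^kQ\|\lesssim_k\|Q\|^{2k+1}$.
\end{lemma}

\begin{proof}
By positivity, $\|Q\|^2\geq\sum\|R_{z_j}\|^2=2\pi\sum(\Im z_j)^{-1}$. Now use $R_z\leq2/\Im z$ and $|\partial_x^kR_z|\lesssim_k(\Im z)^{-k}R_z$.
\end{proof}

For $t\geq0$, let $S_t$ be multiplication by $e^{itx}$ on $L^2_+$. Its adjoint is the backward shift, $\widehat{S_t^*f}(\xi)=\widehat f(\xi+t)$ for $\xi\geq0$. Let $\Rat$ be the space of rational functions in $L^2_+$. Their Fourier transforms are decaying exponential polynomials on $[0,\infty)$. Hence $\Rat$ is dense in each $H^r_+$, and each of its elements lies in a finite-dimensional $S_t^*$-invariant subspace of $\Rat$.

We call $P$ \emph{admissible} if it is the orthogonal projection onto a finite-dimensional subspace of $\Rat$. Given an orthonormal basis $\{f_j\}$ of its range and a second admissible $P'$, we define
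\begin{gather*}
\rho_P=\sum_j|f_j|^2,\qquad G_P=\int_0^\infty S_t^*PS_t\,dt,\\
\Delta(P,P')=\tr\bigl\{(1-P')G_P\bigr\}=\int_0^\infty\bigl\|(1-P')S_t^*P\bigr\|_{\HS}^2\,dt .
\end{gather*}
The operator $G_P$ is nonnegative and has finite rank, and its range lies in $\Rat$.

The model space $K_\theta=L^2_+\ominus\theta L^2_+$ is invariant under $S_t^*$ and has the orthonormal basis
\[
\sqrt{\tfrac{\Im z_j}{\pi}}\ \frac1{x-\bar z_j}\prod_{k<j}\frac{x-z_k}{x-\bar z_k},\qquad1\leq j\leq\deg\theta.
\]
So the projection $P_\theta$ onto $K_\theta$ is admissible, $2\pi\rho_{P_\theta}=Q_\theta$, and $\Delta(P_\theta,P_\theta)=0$.

\begin{lemma}\label{L:identity}
If $P$ is admissible, $\theta$ is a Blaschke product, and $u\in L^2(\R)$, then
\begin{gather}
\|u\|^2+4\pi\tr\{PL_u\}=\|u-2\pi\rho_P\|^2+4\pi\Delta(P,P),\label{id1}\\
\|2\pi\rho_P-Q_\theta\|^2=4\pi\bigl[\Delta(P,P_\theta)+\Delta(P_\theta,P)-\Delta(P,P)\bigr].\label{id2}
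\end{gather}
\end{lemma}

\begin{proof}
We have $\tr G_P=\sum_j\int_0^\infty\xi|\widehat{f_j}|^2\,d\xi=\tr\{PL_0\}$. If $\{f_k'\}$ is an orthonormal basis of $\Ran P'$, then Plancherel gives
\[
\tr\{P'G_P\}+\tr\{PG_{P'}\}=\sum_{j,k}\int_\R\bigl|\langle f'_k,e^{-itx}f_j\rangle\bigr|^2\,dt=2\pi\int\rho_P\,\rho_{P'}\,dx .
\]
Both identities follow by expanding the squares.
\end{proof}

By the min-max principle and the density of $\Rat$ in the form domain,
\begin{equation}\label{KyFan}
\D_N(u)=\inf\bigl\{\|u\|^2+4\pi\tr\{PL_u\}:\ P\text{ admissible},\ \rank P\leq N\bigr\}.
\end{equation}
Taking $P=P_\theta$ and using \eqref{id1} proves the lower bounds in Theorem~\ref{T:trace}. In particular, \eqref{D nu} gives
\begin{equation}\label{nu Q}
\nu_{N,Q}=0\qtq{for all}Q\in\M_N,\quad1\leq N\leq\infty.
\end{equation}

\section{A quantitative Beurling--Lax theorem}\label{S:Beurling}

By the Beurling--Lax theorem, $\Delta(P,P)=0$ only if $P=P_\theta$ for some $\theta$. In this section we prove the following stable version.

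\begin{prop}\label{P:Beurling}
Let $P$ be admissible with $\rank P\leq N$, and let $\alpha>9\Delta(P,P)$. There is a Blaschke product $\theta$ of degree at most $N$ such that
\begin{equation}\label{two bounds}
\Delta(P,P_\theta)\leq\Delta(P,P)+N\alpha\qtq{and}\Delta(P_\theta,P)\leq17N\alpha .
\end{equation}
\end{prop}

The second bound relies on an abstract lemma. Note that the lemma allows the spectrum of $G$ to come arbitrarily close to $1$.

\begin{lemma}\label{L:abstract}
Let $G\geq0$ be a bounded operator with $G-1$ invertible. Let $P$ be a finite-rank orthogonal projection such that $P^\perp GP^\perp\leq\frac19$, where $P^\perp=1-P$. If $\Gamma\geq0$ has rank at most $N$ and
\begin{equation}\label{T hyp}
T:=\tr\bigl\{\Gamma(G-1)^{-1}\bigr\}\geq\tfrac12\bigl\|P(G-1)^{-1}\Gamma\bigr\|_{\HS}^2,
\end{equation}
then $\tr\{P^\perp\Gamma\}\leq17N$.
\end{lemma}

\begin{proof}
Write $G_{jk}$ for the blocks of $G$, with index $1$ for $\Ran P$ and index $2$ for $\Ran P^\perp$. Define
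\[
B=(1-G_{22})^{-1},\qquad\Theta=G_{12}BG_{21},\qquad\Sigma=G_{11}-1+\Theta .
\]
Then $1\leq B\leq\frac98$ and $G_{22}\leq\frac18B^{-1}$. Given $p\in\Ran P$, put $q=BG_{21}p$. Since $G\geq0$,
\[
\langle p,\Theta p\rangle^2=\langle q,Gp\rangle^2\leq\langle q,G_{22}q\rangle\langle p,G_{11}p\rangle\leq\tfrac18\langle p,\Theta p\rangle\langle p,G_{11}p\rangle .
\]
Hence $\Theta\leq\frac18G_{11}\leq\frac18(\Sigma+1)$. Split $P=E+F$, where $E$ is the spectral projection of $\Sigma$ for the interval $(1,\infty)$. Then
\begin{equation}\label{EF}
E\Theta E\leq\tfrac14\Sigma E\qtq{and}\|BG_{21}F\|^2\leq\tfrac98\|F\Theta F\|\leq\tfrac9{32}.
\end{equation}

Let $\Psi=\Gamma^{1/2}$ and $\phi=P(G-1)^{-1}\Psi$. Solving the block system gives
\[
P^\perp(G-1)^{-1}\Psi=B(G_{21}\phi-P^\perp\Psi)\qtq{and}\Sigma\phi=P\Psi+G_{12}BP^\perp\Psi .
\]
Setting $y=\|B^{1/2}P^\perp\Psi\|_{\HS}$, we deduce that
\begin{equation}\label{S def}
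S:=T+y^2=\tr\{\Psi(P+BG_{21})\phi\}=\tr\{\phi^*\Sigma\phi\}.
\end{equation}
As $T\geq0$ and $\tr\{P^\perp\Gamma\}\leq y^2$, it suffices to prove $S\leq17N$.

For any bounded $V$, the hypotheses on $\Gamma$ give
\[
|\tr\{\Psi V\phi\}|=\bigl|\tr\{VP(G-1)^{-1}\Gamma\}\bigr|\leq\|V\|\sqrt{2NT}.
\]
We apply this to $V=F+BG_{21}F$ and to $V=P+BG_{21}F$. By \eqref{EF}, both satisfy $\|V\|^2\leq\frac{41}{32}$, so both traces are bounded by $b:=(\frac{41}{16}NS)^{1/2}$. The first choice yields
\[
a^2:=\tr\{\phi^*\Sigma E\phi\}=S-\tr\{\Psi(F+BG_{21}F)\phi\}\leq S+b .
\]
The second choice, with \eqref{S def} and \eqref{EF}, yields
\[
S\leq b+|\tr\{\Psi BG_{21}E\phi\}|\leq b+\tfrac12ya\leq b+\tfrac12\sqrt{S(S+b)}\leq\tfrac54b+\tfrac12S .
\]
Therefore $S\leq\frac52b$, that is, $S\leq\frac{25}4\cdot\frac{41}{16}N\leq17N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:Beurling}]
Write $G=G_P$ and let $\{f_j\}$ be an orthonormal basis of $\Ran P$. After decreasing $\alpha$ slightly, we may assume that $\Xi:=G-\alpha$ is invertible. Both $\Xi$ and $\Xi^{-1}$ preserve $\Rat$. Also,
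\begin{equation}\label{G22}
P^\perp GP^\perp\leq\tr\{P^\perp G\}=\Delta(P,P)<\tfrac\alpha9,
\end{equation}
so $\Xi$ has at most $N$ positive eigenvalues.

\emph{Step 1: Construction of $\theta$.} The antilinear Hankel operators $H_jh=\Pi(f_j\bar h)$ satisfy $\langle k,H_jh\rangle=\langle h,H_jk\rangle$. By Plancherel,
\begin{equation}\label{G Hankel}
\langle h,Gh\rangle=2\pi\sum_j\|H_jh\|^2,\qtq{so}G=2\pi\sum_jH_j^2 .
\end{equation}
Define the rational functions
\[
n=-2\pi\,\Xi^{-1}\Pi\rho_P,\qquad m=1+n,\qquad\psi_j=\Pi(f_j\bar m)=f_j+H_jn .
\]
Since $\Pi\rho_P=\sum H_jf_j$, we have $\alpha n=2\pi\sum\Pi(f_j\bar\psi_j)$. Multiplication by $\bar m$ or $\bar\psi_j$ preserves $L^2_-$. Hence, modulo $L^2_-$,
\[
\alpha(|m|^2-1)\equiv\alpha\bar mn\equiv2\pi\sum_j\bar mf_j\bar\psi_j\equiv2\pi\sum_j|\psi_j|^2 .
\]
A real-valued element of $L^2_-$ is zero. Thus
\begin{equation}\label{pointwise}
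\alpha|m|^2=\alpha+2\pi\sum_j|\psi_j|^2\qtq{on}\R .
\end{equation}
In particular, $m$ has no real zeros. Let $\theta$ be the Blaschke product formed from the zeros of $m$ in $\C_+$. Then $mL^2_+=\theta L^2_+$.

\emph{Step 2: The first bound.} For $h\in L^2_+$ we have $H_j(mh)=\Pi(\psi_j\bar h)$. So \eqref{G Hankel} and \eqref{pointwise} give $\langle mh,Gmh\rangle\leq\alpha\|mh\|^2$. Consequently, the $k$th largest eigenvalue of the compression of $G$ to $\theta L^2_+$ is at most $\min(\alpha,g_k)$, where $g_1\geq g_2\geq\cdots$ are the eigenvalues of $G$. The trace of this compression is $\Delta(P,P_\theta)$. By Ky Fan's principle, $\sum_{k>N}g_k\leq\tr\{P^\perp G\}=\Delta(P,P)$. This proves the first bound in \eqref{two bounds}.

\emph{Step 3: A Lyapunov identity on $K_\theta$.} For $h\in\Rat$, write $Zh=\frac d{dt}S_t^*h|_{t=0}$ and $\ell(h)=\widehat h(0^+)$. Integrating by parts in $\xi$, and in $t$, respectively, we find
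\[
\langle Zh,k\rangle+\langle h,Zk\rangle=-\overline{\ell(h)}\ell(k),\qquad\langle ZGh,k\rangle+\langle h,ZGk\rangle=-\langle h,Pk\rangle
\]
for $h,k\in\Rat$. Combining these, with both vectors equal to $\Xi^{-1}k$, gives
\begin{equation}\label{Lyap}
2\Re\langle Zk,\Xi^{-1}k\rangle=-\|P\Xi^{-1}k\|^2+\alpha|\ell(\Xi^{-1}k)|^2 .
\end{equation}

We claim that the last term vanishes for $k\in K_\theta$. From $\ell(H_jh)=(2\pi)^{-1/2}\langle h,f_j\rangle$ and \eqref{G Hankel}, we get $\ell(Gh)=\sqrt{2\pi}\langle\Pi\rho_P,h\rangle$. Therefore
\[
-\alpha\,\ell(\Xi^{-1}k)=\ell(k)-\ell(G\Xi^{-1}k)=\ell(k)+\tfrac1{\sqrt{2\pi}}\langle n,k\rangle=\widehat{\bar mk}(0^+).
\]
If $k\in K_\theta$, then $k\perp mL^2_+$. So $\bar mk\in L^2_-$, and the claim follows.

Since $K_\theta$ is invariant under $S_t^*$, we may integrate \eqref{Lyap} along this semigroup to obtain
\begin{equation}\label{positive}
\langle k,\Xi^{-1}k\rangle=\int_0^\infty\|P\Xi^{-1}S_t^*k\|^2\,dt\qtq{for all}k\in K_\theta .
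\end{equation}
In particular, $K_\theta$ meets the negative spectral subspace of $\Xi$ trivially. That subspace has codimension at most $N$, so $\deg\theta=\dim K_\theta\leq N$.

\emph{Step 4: The second bound.} We now regard $Z$ as an operator on $K_\theta$, where $Z+Z^*\leq0$ and $e^{tZ}\to0$ exponentially. The operator $\Gamma:=G_{P_\theta}$ vanishes on $K_\theta^\perp$ and equals $\int_0^\infty e^{tZ}e^{tZ^*}dt$ on $K_\theta$. Thus $Z\Gamma+\Gamma Z^*=-1$ on $K_\theta$, and so
\[
Z\Gamma^2+\Gamma^2Z^*=-2\Gamma-\Gamma(Z+Z^*)\Gamma\geq-2\Gamma .
\]
Conjugating by the semigroup and integrating gives $\Gamma^2\leq2\int_0^\infty e^{tZ}\Gamma e^{tZ^*}dt$. Now sum \eqref{positive} over $k=\Gamma^{1/2}k_i$, with $\{k_i\}$ an orthonormal basis of $K_\theta$:
\[
\tr\{\Gamma\Xi^{-1}\}=\int_0^\infty\tr\bigl\{P\Xi^{-1}e^{tZ}\Gamma e^{tZ^*}P_\theta\Xi^{-1}P\bigr\}\,dt\geq\tfrac12\|P\Xi^{-1}\Gamma\|_{\HS}^2 .
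\]
Together with \eqref{G22}, this shows that Lemma~\ref{L:abstract} applies to $G/\alpha$ and $\Gamma/\alpha$. We conclude that $\Delta(P_\theta,P)=\tr\{P^\perp\Gamma\}\leq17N\alpha$.
\end{proof}

\begin{proof}[Proof of \eqref{trace N}]
Let $P$ be admissible with $\rank P\leq N$. By \eqref{id2} and Proposition~\ref{P:Beurling}, with $\alpha$ decreasing to $9\Delta(P,P)$,
\[
\dist_{L^2}(2\pi\rho_P,\M_N)^2\leq162N\cdot4\pi\Delta(P,P).
\]
The triangle inequality and Cauchy--Schwarz then give
\[
\dist_{L^2}(u,\M_N)^2\leq(1+162N)\bigl[\|u-2\pi\rho_P\|^2+4\pi\Delta(P,P)\bigr].
\]
Take the infimum over $P$, using \eqref{id1} and \eqref{KyFan}.
\end{proof}

\section{Multisolitons of unrestricted order}\label{S:Inf}

This section proves \eqref{trace inf}. By \eqref{KyFan}, $\D_\infty$ is upper semicontinuous on $L^2(\R)$. So it suffices to treat the dense set of nonzero $u\in C_c^\infty(\R)$ with $\int u\in2\pi\Z$. For such $u$, put
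\[
U(x)=\exp\Bigl(i\int_{-\infty}^xu\Bigr),\qtq{so that}U-1\in C_c^\infty(\R).
\]

\begin{lemma}\label{L:gauge}
We have $\|\Pi_-U'\|^2\leq\D_\infty(u)$.
\end{lemma}

\begin{proof}
For $f\in\Rat$,
\[
\langle f,L_uf\rangle=\langle\bar Uf,-i\partial_x(\bar Uf)\rangle\geq-\tfrac1{2\pi}\int_0^\infty t\,\bigl|\langle e^{-itx}(U-1),f\rangle\bigr|^2\,dt .
\]
We sum over an orthonormal basis of the range of an admissible $P$. By Bessel's inequality,
\[
4\pi\tr\{PL_u\}\geq-2\int_0^\infty t\int_t^\infty|\widehat{U-1}(\xi)|^2\,d\xi\,dt=-\|\Pi U'\|^2 .
\]
As $\|U'\|=\|u\|$, the claim follows from \eqref{KyFan}.
\end{proof}

The next lemma makes an anti-analytic function uniformly close to an analytic one by multiplying it by a Blaschke product of controlled size.

\begin{lemma}\label{L:dbar}
Let $g=\Pi_-\varphi$ with $\varphi\in C_c^\infty(\R)$, and let $\eta>0$. There are a Blaschke product $W$ and a function $e\in H^1(\R)$ such that $gW-e\in L^2_+$ and
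\[
\|Q_W\|\lesssim\eta^{-1}\|g'\|,\qquad\|e\|_{L^\infty}\lesssim\eta,\qquad\|e'\|\leq\|g'\|,
\]
with absolute implicit constants.
\end{lemma}

\begin{proof}
We may assume $g\neq0$. We identify functions with their Poisson extensions to $\C_+$, write $z=x+iy$, and let $\mathsf M$ be the uncentered maximal operator. Note that $|\partial_x^2g(z)|\lesssim_\varphi(1+|z|)^{-3}$.

\emph{Step 1: Choice of $W$.} Let $\omega=\eta^{-1}(\mathsf M|g'|^{3/2})^{2/3}$ and $\omega(I)=\int_I\omega$. The function $\omega$ is bounded, and $\|\omega\|\lesssim\eta^{-1}\|g'\|$. Coifman and Rochberg \cite{CR} proved that $(\mathsf Mf)^a$ is an $A_1$ weight for $0<a<1$, with constant depending only on $a$. We apply this to $\omega^{5/4}$. With H\"older's inequality, it gives
\begin{equation}\label{A1}
\frac{|I|}{|J|}\lesssim\frac{\omega(I)}{\omega(J)}\lesssim\Bigl(\frac{|I|}{|J|}\Bigr)^{1/5}\qtq{for intervals}I\subseteq J .
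\end{equation}

For each dyadic interval $I$, let $T_I=I\times(\frac12|I|,|I|]\subset\C_+$. Let $z_I$ be the center of $T_I$ and $n_I=\lfloor\omega(I)^{1/2}\rfloor$. Given a large $\varrho$, let $W$ have a zero of order $n_I$ at $z_I$ for each $I$ such that $T_I$ meets the disk $\{|z|\leq\varrho\}$. There are finitely many zeros because $\omega$ is bounded.

Since $\omega(I)\leq|I|\,\mathsf M\omega(x)$ for $x\in I$, and $n_I=0$ unless $\omega(I)\geq1$, summing a geometric series gives $\sum_{I\ni x}n_I/|I|\lesssim\mathsf M\omega(x)$. For $h\geq0$ we have $\int hR_{z_I}\lesssim\inf_I\mathsf Mh$, and so $\int hQ_W\lesssim\int\mathsf Mh\cdot\mathsf M\omega$. Thus $\|Q_W\|\lesssim\|\omega\|\lesssim\eta^{-1}\|g'\|$.

\emph{Step 2: Choice of $e$.} For $x_0\in\R$, define
\[
e(x_0)=-\frac2\pi\iint_{\C_+}y\,\partial_x^2g(z)\,W(z)\,R_z(x_0)\,dx\,dy .
\]
By Minkowski's inequality and the decay of $\partial_x^2g$, we have $e\in L^2(\R)$. For $h\in L^2(\R)$,
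\begin{equation}\label{e dual}
\int_\R eh\,dx=-4\iint_{\C_+}y\,\partial_x^2g\cdot Wh\,dx\,dy .
\end{equation}
If $h\in L^2_+$, then $Wh\in L^2_+$. Plancherel and $\int_0^\infty ye^{-2\xi y}dy=(2\xi)^{-2}$ then show that the right-hand side equals $\int_\R gWh$. Hence $gW-e\in L^2_+$. The same computation gives $4\iint y|\partial_xh|^2=\|h\|^2$ for every $h\in L^2(\R)$. Replacing $h$ by $h'$ in \eqref{e dual} and using Cauchy--Schwarz and $|W|\leq1$, we get $\|e'\|\leq\|g'\|$.

\emph{Step 3: The uniform bound.} The region $|z|>\varrho$ contributes $O_\varphi(\varrho^{-1})$ to $e(x_0)$, which is at most $\eta$ for large $\varrho$. On each box $T_I$ meeting the disk,
\[
y|\partial_x^2g|\lesssim\inf_I\mathsf Mg'\leq\eta\,\frac{\omega(I)}{|I|}\qtq{and}|W|\leq q^{n_I},
\]
with an absolute constant $q<1$. Let $\chi(t)=\min(t,t^{-1})^{1/2}$. Then $\omega(I)q^{n_I}\lesssim\chi(\omega(I))$, and so
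\[
|e(x_0)|\lesssim\eta+\eta\sum_I\chi(\omega(I))\Bigl(\frac{|I|}{|I|+\dist(x_0,I)}\Bigr)^2 .
\]
Put $t_j=\omega([x_0-2^j,x_0+2^j])$. For each $k\geq0$ there are $O(2^k)$ dyadic intervals with $|I|=2^j$ and $2^{j+k}\leq|I|+\dist(x_0,I)<2^{j+k+1}$. By \eqref{A1}, they satisfy $2^{-k}\lesssim\omega(I)/t_j\lesssim2^k$. The sum over $I$ is therefore bounded by a multiple of $\sum_{j\in\Z}\sum_{k\geq0}2^{-k/2}\chi(t_j)$. This is $O(1)$, because \eqref{A1} also gives $t_{j+l}\gtrsim2^{l/5}t_j$ for $l\geq0$.
\end{proof}

\begin{proof}[Proof of \eqref{trace inf}]
Apply Lemma~\ref{L:dbar} to $g=\Pi_-(U-1)$ and set $m=UW-e$. Then
\[
m-1=(W-1)+W\,\Pi(U-1)+(gW-e)\in H^1_+ .
\]
By changing $e$ slightly in $H^1$, we may arrange that $m-1\in\Rat$, while $\|e\|_{L^\infty}\lesssim\eta$ and $\|e'\|\leq\|g'\|+\eta\|u\|$. If $\eta\leq\eta_0$, a small absolute constant, then $|m|\geq\frac12$ on $\R$. Write $m=\theta O$, where $\theta$ is a Blaschke product and $O$ has no zeros in $\overline{\C_+}$. Then $O'/O\in\Rat$ and
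\[
\frac{O'}O=i(u+Q_W-Q_\theta)+r,\qtq{where}r=\frac{i(u+Q_W)e-e'}m .
\]
The real and imaginary parts of an element of $L^2_+$ have the same norm. Hence $\|u+Q_W-Q_\theta\|\leq2\|r\|$, and so
\[
\dist_{L^2}(u,\M_\infty)\leq\|Q_W\|+2\|r\|\lesssim\eta^{-1}\|g'\|+\eta\|u\|\qtq{for}0<\eta\leq\eta_0 .
\]
By Lemma~\ref{L:gauge}, $\|g'\|^2\leq\D_\infty(u)\leq\|u\|^2$. Optimizing in $\eta$ completes the proof.
\end{proof}

\section{Orbital stability of (BO)}\label{S:OStab}

Throughout this section, implicit constants may depend on $s$ and $A$, but not on $N\in\{1,2,\dots,\infty\}$.

Fix a smooth function $\psi:\R\to[0,1]$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. We split $u_+$ into parts of low and high energy:
\[
\Phi(u)=\psi(L_u)u_+\qtq{and}\Upsilon(u)=u_+-\Phi(u).
\]
By \eqref{nu Q}, $\Upsilon(Q)=0$ for every $Q\in\M_\infty$. By \eqref{equiv}, on bounded subsets of $H^s$,
\begin{equation}\label{Ups}
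\|\Upsilon(u)\|_{H^s}^2\simeq\int\bigl(1-\psi(E)\bigr)^2(E+\kappa)^{2s}\,d\mu_u(E),
\end{equation}
and the right-hand side is conserved.

\begin{lemma}\label{L:Phi}
Fix $s>-\frac12$. For $u,v$ in the ball of radius $A$ in $H^s$,
\[
\|\Phi(u)-\Phi(v)\|_{H^{s+1}}\lesssim\|u-v\|_{H^s}.
\]
In particular, $\|Q\|_{H^{s+1}}\lesssim\|Q\|_{H^s}$ for all $Q\in\M_\infty$ in this ball.
\end{lemma}

\begin{proof}
Fix an integer $k\geq s+1$. Since $L_u+\kappa\geq1$, there is $\phi\in C_c^\infty(\R)$, independent of $u$, such that $\Phi(u)=\Res_u^k\,\phi(\Res_u)\,\Res_uu_+$. By \eqref{res}, the vector $\Res_uu_+\in L^2$ and the operator $\Res_u^k:L^2_+\to H^{s+1}_+$ are bounded and Lipschitz functions of $u$. So is $\phi(\Res_u):L^2_+\to L^2_+$, by Fourier inversion and the bound $\|e^{it\Res_u}-e^{it\Res_v}\|\leq|t|\,\|\Res_u-\Res_v\|$. For the last claim, take $u=Q$ and $v=0$.
\end{proof}

When $s<0$, we need a substitute for $\D_N$. We use the deficit in the variational characterization of \cite{BKV}, which is conserved:
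\[
\B_N(u)=\int\frac{d\nu_{N,u}(E)}{E+\kappa}=\beta(\kappa;u)-2\pi\sum_{j\leq N}\frac{|\la_j(u)|}{\kappa+\la_j(u)}\geq0 .
\]

\begin{lemma}\label{L:concave}
Fix $-\frac12<s<0$ and let $\kappa$ be sufficiently large. For $u,v$ in the ball of radius $A$ in $H^s$,
\[
\B_N(v)\leq2\B_N(u)+O\bigl(\|u-v\|_{H^s}^2\bigr).
\]
\end{lemma}

\begin{proof}
Choose $\kappa$ for the ball of radius $3A$. On this ball, the map
\[
u\mapsto\langle f,\Res_uf\rangle=\sup_h\bigl[2\Re\langle f,h\rangle-\langle h,(L_u+\kappa)h\rangle\bigr]
\]
is convex for each $f$. Hence so is
\[
u\mapsto\sum_{j\leq N}\frac{|\la_j(u)|}{\kappa+\la_j(u)}=\sup_P\,\tr\{P(\kappa\Res_u-1)\},
\]
where $P$ runs over finite-rank orthogonal projections with $\rank P\leq N$. The derivative of $\Res_u$ in a direction $w$ is $\Res_u\Pi w\Res_u$. So \eqref{res0} shows that $\beta(\kappa;\cdot)$ has bounded second derivative on the ball. Therefore
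\begin{align*}
\B_N(v)+\B_N(2u-v)-2\B_N(u)&\leq\beta(\kappa;v)+\beta(\kappa;2u-v)-2\beta(\kappa;u)\\
&\lesssim\|u-v\|_{H^s}^2 .
\end{align*}
Finally, $\B_N(2u-v)\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The last assertion follows from \eqref{trace N} and the conservation of $\D_N$.

For the rest, let $\dist_{H^s}(u(0),\M_N)<\delta\leq2A$, and choose $Q\in\M_N$ with $\|u(0)-Q\|_{H^s}<\delta$. Put $\eps=\sqrt N\delta$ if $N<\infty$, and $\eps=\sqrt\delta$ if $N=\infty$. Fix $t\in\R$ and write $u=u(t)$. We must show that $\dist_{H^s}(u,\M_N)\lesssim\eps$.

By Lemma~\ref{L:res}, $\|u\|_{H^s}\lesssim1$. Since $\Upsilon(Q)=0$, Lemma~\ref{L:Phi} gives $\|\Upsilon(u(0))\|_{H^s}\lesssim\delta$. By \eqref{Ups},
\begin{equation}\label{Ups small}
\|\Upsilon(u)\|_{H^s}\lesssim\delta .
\end{equation}

\emph{Case 1: $s\geq0$.} Here $\D_N(u)=\D_N(u(0))\leq\delta^2$. By Theorem~\ref{T:trace}, there is $\tilde Q\in\M_N$ with $\|u-\tilde Q\|\lesssim\eps$. We may assume $\|\tilde Q\|\leq2\|u\|$, since otherwise $0$ is closer to $u$. Lemma~\ref{L:smooth} then gives $\|\tilde Q\|_{H^s}\lesssim1$. We have
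\[
u_+-\tilde Q_+=\Upsilon(u)+\Phi(u)-\Phi(\tilde Q).
\]
So \eqref{Ups small} and Lemma~\ref{L:Phi}, applied at regularity $r\in[0,s]$, yield
\[
\|u-\tilde Q\|_{H^{\min(r+1,s)}}\lesssim\delta+\|u-\tilde Q\|_{H^r}.
\]
Iterating from $r=0$ gives $\|u-\tilde Q\|_{H^s}\lesssim\eps$.

\emph{Case 2: $s<0$.} We replace $u$ by a nearby function in $L^2(\R)$. Let $\chi_{\leq K}$ and $\chi_{>K}$ be the sharp Fourier cutoffs at frequency $K$, and consider the equation
\begin{equation}\label{fixed}
v_+=\chi_{\leq K}u_++\chi_{>K}\Phi(v)
\end{equation}
for a real $v$ with $\|v\|_{H^s}\leq\|u\|_{H^s}+1$. By Lemma~\ref{L:Phi}, the last term has size and Lipschitz constant $O(K^{-1})$ in $H^s$. So for $K=K(s,A)$ large, \eqref{fixed} has a solution, and $\|v\|_{L^2}\lesssim1$. From
\[
v_+-u_+=\chi_{>K}\bigl[\Phi(v)-\Phi(u)-\Upsilon(u)\bigr]
\]
and \eqref{Ups small}, we obtain $\|u-v\|_{H^s}\lesssim\delta$, and hence also $\|\Upsilon(v)\|_{H^s}\lesssim\delta$. But \eqref{fixed} implies $\chi_{>K}\Upsilon(v)=0$. Therefore $\|\Upsilon(v)\|_{L^2}\lesssim\delta$.

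By \eqref{nu Q}, $\B_N(Q)=0$. Applying Lemma~\ref{L:concave} twice, on a ball containing all the functions involved, we get
\[
\B_N(v)\lesssim\B_N(u)+\delta^2=\B_N(u(0))+\delta^2\lesssim\delta^2 .
\]
We split the measure $\nu_{N,v}$ at $E=1$ and use \eqref{D nu}:
\[
\tfrac12\D_N(v)\leq(\kappa+1)\B_N(v)+\|\Upsilon(v)\|_{L^2}^2\lesssim\delta^2 .
\]
Theorem~\ref{T:trace} now gives $\dist_{H^s}(u,\M_N)\leq\|u-v\|_{H^s}+\dist_{L^2}(v,\M_N)\lesssim\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Lambda}]
Constants may now depend on $\Lambda=\{\la_1<\dots<\la_N\}$. Let $\dist_{H^s}(u(0),\M(\Lambda))<\delta\leq2$. On $\M(\Lambda)$ we have $\|Q\|^2=4\pi\sum|\la_j|$, so this set is bounded in $H^s$ by Lemma~\ref{L:smooth}. By Lemma~\ref{L:res}, we need only treat small $\delta$.

Fix $t$. By \eqref{main N}, there is $\tilde Q\in\M_N$ with $\|u(t)-\tilde Q\|_{H^s}\lesssim\delta$. Each $\la_j(\cdot)$ is conserved. It is also Lipschitz on bounded subsets of $H^s$, by \eqref{res} and the min-max principle for $\Res_u$. Hence $|\la_j(\tilde Q)-\la_j|\lesssim\delta$ for $j\leq N$. For small $\delta$, it follows that $\tilde Q=Q_{\tilde\Lambda,\vec c}$ for some $\vec c\in\R^N$, where $\tilde\Lambda=\{\la_j(\tilde Q)\}_{j\leq N}$.

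Let $M$ and $\tilde M$ be the matrices \eqref{Matsuno} for $(\Lambda,\vec c)$ and $(\tilde\Lambda,\vec c)$. Then $\|M-\tilde M\|\lesssim\delta$. By \cite[Lemma~3.1]{BKV}, $\|M(x)^{-1}\|\lesssim\max_j(1+|x-c_j|)^{-1}$ uniformly in $\vec c$, and a Neumann series gives the same bound for $\tilde M$. Since $\partial_xM^{-1}=iM^{-2}$, and likewise for $\tilde M$, the resolvent identity gives $\|\tilde Q-Q_{\Lambda,\vec c}\|_{H^k}\lesssim_k\delta$ for every $k$. Thus $\|u(t)-Q_{\Lambda,\vec c}\|_{H^s}\lesssim\delta$.
\end{proof}

\section{Optimality}\label{S:Sharp}

We now prove Theorem~\ref{T:sharp} by perturbing the $N$-soliton $Q^0=NR_i$. In this section $N$ is fixed, and implicit constants may depend on it. Let
\[
b(x)=\frac{x-i}{x+i}\qtq{and}e_k=\frac{b^k}{\sqrt\pi\,(x+i)}=\frac{b^k(1-b)}{2i\sqrt\pi},\quad k\geq0 .
\]
The $e_k$ form an orthonormal basis of $L^2_+$, and direct computation gives
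\begin{equation}\label{tridiag}
L_0e_k=(k+\tfrac12)e_k-\tfrac{k+1}2e_{k+1}-\tfrac k2e_{k-1}.
\end{equation}
For small $\tau>0$, let $P_\tau$ be the orthogonal projection onto the span of the vectors $e_j+\tau e_{j+N+2}$, $0\leq j<N$. Define
\[
u^\tau=2\pi\rho_{P_\tau}=\frac{2N}{1+x^2}\cdot\frac{|1+\tau b^{N+2}|^2}{1+\tau^2}.
\]
As $4(1+x^2)^{-1}=2-b-\bar b$, we have
\begin{equation}\label{u tau}
u^\tau_+=i\sqrt\pi N\Bigl[e_0-\frac\tau{1+\tau^2}(e_{N+1}-e_{N+2})\Bigr].
\end{equation}

\begin{lemma}\label{L:example}
As $\tau\to0$,
\[
\D_N(u^\tau)\leq8\pi N\tau^2+O(\tau^4)\qtq{and}\dist_{L^2}(u^\tau,\M_\infty)^2\geq4\pi N^2\tau^2-o(\tau^2).
\]
\end{lemma}

\begin{proof}
By \eqref{tridiag} and \eqref{u tau},
\[
\tr\{P_\tau L_0\}=\frac{N^2}2+\frac{N(N+2)\tau^2}{1+\tau^2}\qtq{and}\|u^\tau\|^2=2\pi N^2+\frac{4\pi N^2\tau^2}{(1+\tau^2)^2}.
\]
By \eqref{KyFan}, $\D_N(u^\tau)\leq4\pi\tr\{P_\tau L_0\}-\|u^\tau\|^2$. This gives the first claim.

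For the second, choose $Q^\tau=Q_{\theta_\tau}$ with $\|u^\tau-Q^\tau\|\leq\dist_{L^2}(u^\tau,\M_\infty)+\tau^2$. Then $\|Q^\tau-Q^0\|\lesssim\tau$. So $\theta_\tau(x)/\theta_\tau(0)=\exp(i\int_0^xQ^\tau)$ converges to $(-b)^N$ boundedly on $\R$, and hence locally uniformly on $\C_+$. By Hurwitz's theorem, $\theta_\tau$ has $N$ zeros $z_1,\dots,z_N$ that tend to $i$. Write $Q^\tau=Q_1+Q_2$, with $Q_1=\sum_{j\leq N}R_{z_j}$ and $Q_2\in\M_\infty$.

Let $p_k=\sum_{j\leq N}b(z_j)^k$, so $p_0=N$. The Poisson formula gives
\[
\langle Q_1,e_k\rangle=2\pi\sum_{j\leq N}e_k(z_j)=-i\sqrt\pi\,(p_k-p_{k+1}).
\]
Let $q(w)=\prod_{j\leq N}(1-b(z_j)w)$, and let $\eps$ be the largest modulus of a coefficient of $q-1$. Then $\eps\to0$ as $\tau\to0$, and
\[
\sum_{k\geq1}p_kw^k=-\frac{wq'(w)}{q(w)}=-wq'(w)+O(\eps^2)\qtq{uniformly on}|w|=1 .
\]
Since $wq'(w)$ is a polynomial of degree at most $N$, we deduce that
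\[
\|Q_1-Q^0\|\lesssim\eps\lesssim\max_{k<N}|\langle Q_1-Q^0,e_k\rangle|\qtq{and}\langle Q_1,e_k\rangle=O(\eps^2)\text{ for }k>N .
\]
In particular, $\|Q_2\|\lesssim\tau+\eps$. By Lemma~\ref{L:smooth},
\[
|\langle Q_2,e_k\rangle|\lesssim\|Q_2\|_{L^4}\lesssim\|Q_2\|^{3/2}\lesssim(\tau+\eps)^{3/2}.
\]
Thus $\eps\lesssim\tau+(\tau+\eps)^{3/2}$, which forces $\eps\lesssim\tau$. Consequently, $\langle Q^\tau,e_k\rangle=O(\tau^{3/2})$ for $k=N+1$ and $k=N+2$. Comparing these two coefficients with \eqref{u tau} proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:sharp}]
By Lemma~\ref{L:example}, we may fix $\tau$ such that
\[
d:=\dist_{L^2}(u^\tau,\M_\infty)>\tfrac12\sqrt{N\D_N(u^\tau)}.
\]
Let $v$ be the solution with $v(0)=u^\tau$. It belongs to every $H^k(\R)$.

We use the following consequence of \cite[Theorem~1.5]{BKV2}, which for our data is also contained in \cite{GGM}. For each negative eigenvalue $\la_j$ of $L_{v(0)}$, there is $z_j$ with $\Im z_j=(2|\la_j|)^{-1}$ such that $v(t,\cdot-2\la_jt)\rightharpoonup R_{z_j}$ in $L^2(\R)$ as $t\to\infty$. Let $q(t)\in\M_N$ be the sum of $R_{z_j}(\cdot+2\la_jt)$ over those negative eigenvalues with $j\leq N$. The speeds are distinct and $\|R_{z_j}\|^2=4\pi|\la_j|$. So both $\|q(t)\|^2$ and $\langle v(t),q(t)\rangle$ tend to $4\pi\sum_{j\leq N}|\la_j|$, and $\|v(t)-q(t)\|^2\to\D_N(u^\tau)$. We may thus fix $T$ with
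\begin{equation}\label{L2 example}
d>\tfrac12\sqrt N\,\|v(T)-q(T)\| .
\end{equation}
For $s=0$ and without the size constraint, the solution $v(T+\cdot)$ and the time $-T$ do what is required.

In general we rescale. Write $f_h(x)=hf(hx)$ for $0<h\leq1$. This map preserves each $\M_N$, the function $u(t)=v(T+h^2t)_h$ solves \eqref{BO}, and
\[
h^{-1/2}\|f_h\|_{H^s}=\bigl\|(1+h|\xi|)^s\widehat f\,\bigr\|\longrightarrow\|f\|\qtq{as}h\to0
\]
for $f\in H^{\max(s,0)}$. Hence $\|u(0)\|_{H^s}\leq A$ for small $h$, and
\[
\limsup_{h\to0}h^{-1/2}\dist_{H^s}(u(0),\M_N)\leq\|v(T)-q(T)\| .
\]
Since $u(-T/h^2)=u^\tau_h$, by \eqref{L2 example} it remains to show that
\[
\liminf_{h\to0}h^{-1/2}\dist_{H^s}(u^\tau_h,\M_\infty)\geq d .
\]
This is immediate for $s\geq0$. For $s<0$, we need only consider those $Q\in\M_\infty$ with $\|Q_h\|_{H^s}\leq2\|u^\tau_h\|_{H^s}\lesssim h^{1/2}$. For these, Lemma~\ref{L:Phi} gives $\|Q\|=h^{-1/2}\|Q_h\|\lesssim1$, and Lemma~\ref{L:smooth} gives $\|Q'\|\lesssim1$. Therefore
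\[
h^{-1/2}\|u^\tau_h-Q_h\|_{H^s}\geq\|u^\tau-Q\|-h\|(u^\tau-Q)'\|\geq d-O(h),
\]
which completes the proof.
\end{proof}

\end{document}
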